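\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ther}{Theorem}
\newtheorem{cor}[ther]{Corollary}

\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\cp{\mathbf{CP}}
\def\cpbar{\overline{\mathbf{CP}}{}^{2}}
\def\TT{\mathcal{T}}
\def\QQ{\mathcal{Q}}
\def\VV{\mathcal{V}}
\def\s{\mathfrak{s}}
\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\homeo}{Homeo}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\def\spinc{\mathrm{Spin}^c}
\def\dbar{\overline{\diff}}

\begin{document}

\title{Uniform limits of diffeomorphisms in dimension 4}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Since the work of Ruberman~\cite{rub98}, gauge theory has supplied many
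diffeomorphisms of $4$-manifolds which are topologically, but not smoothly,
isotopic to the identity; see~\cite{konno:survey} for a survey. The
topological isotopies come from the theorem of Perron and
Quinn~\cite{perron,quinn,gghkp}, and one would like to know how far from
smooth they must be. In this paper we show that, for a large class of
examples, they must pass through homeomorphisms which cannot be uniformly
approximated by diffeomorphisms. The reason is that Ruberman's invariants,
although defined by differential equations, are continuous in the uniform
topology. We also find the exact range of Sobolev topologies in which they
are continuous, and we prove a form of the conjecture on reflections made at
the end of~\cite{rub98}.

For a closed oriented smooth manifold $Z$, let $\diff(Z)$ and $\homeo(Z)$ be
the groups of orientation preserving diffeomorphisms and homeomorphisms, and
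let $\dbar(Z)$ be the closure of the first in the second. Outside
dimension~$4$, a homeomorphism isotopic to a diffeomorphism is a uniform limit
of diffeomorphisms~\cite{munkres,muller}. Thus $\dbar(Z)$ is a union of
components of $\homeo(Z)$, and every class in the kernel of
$\pi_k\diff(Z)\to\pi_k\homeo(Z)$ already dies in $\dbar(Z)$. In dimension~$4$,
Donaldson and Sullivan~\cite{ds} showed that approximation can fail. This does
not say whether exotic diffeomorphisms survive in $\dbar(Z)$, and some of them
do not. Those found by Kang, Park and Taniguchi~\cite{kpt} on $S^4$ and on the
$K3$ surface are supported in a ball, and shrinking the ball makes them
converge uniformly to the identity.

From now on $Z$ is a simply connected $4$-manifold, and $\TT(Z)\subset\diff(Z)$
is the subgroup acting trivially on homology. By the theorem of Perron and
Quinn, it consists of the diffeomorphisms topologically isotopic to the
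identity. Counting solutions of the Seiberg-Witten equations in families gives
homomorphisms
$$
\SW:\TT(Z)\longrightarrow\bigoplus_{d(\s)=-1}\Z
\qquad\text{and}\qquad
\SW:\pi_k\diff(Z)\longrightarrow\bigoplus_{d(\s)=-k-1}\Z\quad(k\geq1).
$$
The sums run over the $\spinc$ structures of the indicated formal dimension.
The first is defined when $b^+(Z)\ge3$ and the second when $b^+(Z)\geq k+3$.
By the $W^{1,p}$ topology on $\diff(Z)$, for $1\le p<\infty$, we mean the one
induced from $W^{1,p}(Z;\R^N)$ by an embedding $Z\subset\R^N$.

\begin{ther}\label{main}
Suppose that $Z$ contains a smoothly embedded $2$-sphere which has
self-intersection $0$ and is non-zero in homology.
\begin{enumerate}
\item If $b^+(Z)\geq3$, then $\SW$ is locally constant on $\TT(Z)$ in the
uniform topology, and in the $W^{1,p}$ topology for every $p\geq2$.
\item If $k\geq1$ and $b^+(Z)\geq k+3$, then $\SW$ vanishes on the kernel of
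$\pi_k\diff(Z)\to\pi_k\dbar(Z)$.
\end{enumerate}
\end{ther}

The idea is easy to describe. When the normal disc of such a sphere has large
area, the equations have no solutions. Arguments of this kind go back to
Kronheimer and Mrowka~\cite{km}. Konno~\cite{konno:adjunction} stretched along
several disjoint surfaces at once to study families, and
Baraglia~\cite{baraglia} showed that a non-zero invariant prevents a
diffeomorphism from preserving certain surfaces up to isotopy. Our observation
is that isotopy of spheres can be replaced by disjointness from a parallel
copy. Disjointness, unlike isotopy, is preserved by a uniformly small motion.
For a motion which is small in $W^{1,2}$, it still holds for a suitable pair of
parallel copies.

The hypothesis holds whenever $Z$ has an $S^2\times S^2$ summand. Write
$Z_{m,n}=m\cp^2\,\#\,n\cpbar$, and write $\Z^\infty$ for the free abelian group
of countably infinite rank.

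\begin{ther}\label{examples}
Let $Z=Z_{m,n}$, where $m\geq4$ is even and $n>5m$.
\begin{enumerate}
\item The kernel of $\pi_0\dbar(Z)\to\pi_0\homeo(Z)$ surjects onto $\Z^\infty$.
\item If $p<2$, every smooth isotopy class in $\TT(Z)$ contains a sequence
converging to the identity in $W^{1,p}$. If $p\geq2$, the classes with this
property lie in the kernel of a surjection $\TT(Z)\to\Z^\infty$.
\end{enumerate}
\end{ther}

The families of Auckly and Ruberman~\cite{ar} give a corresponding statement
in every degree.

\begin{cor}\label{higher}
For every $k\geq1$ there is a closed simply connected $4$-manifold $Z$ such
that the kernel of $\pi_k\dbar(Z)\to\pi_k\homeo(Z)$ contains $\Z^\infty$.
\end{cor}

These statements resemble Jannaud's theorem~\cite{jannaud} that Dehn-Seidel
twists remain non-trivial among uniform limits of symplectomorphisms. The
exponent $2$ is the one at which White~\cite{white} found that Sobolev maps
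begin to remember their behavior on a $2$-skeleton. Here, however, all the maps
are homotopic, and what is remembered is a smooth isotopy invariant.

The last result concerns the reflection $\rho^S$ in a sphere $S$ of
self-intersection $+1$. Two decompositions $X_0\#\cp^2\cong Z\cong X_1\#\cp^2$
give two such spheres, which can often be arranged to be homologous. Ruberman
conjectured~\cite[\S3.4]{rub98} that, for exotic pairs $X_0,X_1$, the two
reflections are not isotopic. The spheres depend on the identifications with
$Z$, and we prove the conjecture for suitable identifications.

\begin{ther}\label{reflections}
Let $Z$ be as in Theorem~\ref{examples}, and let $S_0,S_1\subset Z$ be
homologous smooth spheres of self-intersection $+1$. There is
$\varphi\in\TT(Z)$ with the following properties.
\begin{enumerate}
\item The reflections $\rho_j=\varphi^j\rho^{S_1}\varphi^{-j}$ in the spheres
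$\varphi^j(S_1)$, $j\in\Z$, are all topologically isotopic to $\rho^{S_0}$, and
they lie in distinct components of $\dbar(Z)$.
\item For all but at most one $j$, the class of $(\rho^{S_0})^{-1}\rho_j$ has
infinite order in $\pi_0\dbar(Z)$, and hence in $\pi_0\diff(Z)$.
\end{enumerate}
\end{ther}

Blowing down $\varphi^j(S_1)$ gives the same manifold as blowing down $S_1$.
We do not prove the conjecture for every choice of the two spheres, and we do
not know whether the sphere in Theorem~\ref{main} is needed. These limitations
are taken up in section~\ref{discussion}.

\section{The invariants and a vanishing principle}

\subsection{Review of the invariants}\label{review}

Fix an orientation of $H^+(Z)$. Let $\Pi$ be the contractible space of pairs
$h=(g,\delta)$, where $g$ is a metric on $Z$ and $\delta$ is a $g$-self-dual
$2$-form, with the $C^\infty$ topology. For a $\spinc$ structure $\s$, consider
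the equations
\begin{equation}\label{sw}
F_A^+=q(\phi)+i\delta,\qquad D_A\phi=0 .
\end{equation}
Their formal dimension is $d(\s)=(c_1(\s)^2-2\chi-3\sigma)/4$. Let
$\Pi_0(\s)\subset\Pi$ be the set of parameters for which \eqref{sw} has no
solution, reducible or irreducible. It is open by compactness, and it is
preserved by every diffeomorphism which preserves~$\s$.

Suppose that $d(\s)=-1$ and $b^+\geq3$. For $f\in\TT(Z)$, choose
$h\in\Pi_0(\s)$, and let $\SW(f,\s)$ be the signed count of solutions over a
generic path from $h$ to $f^*h$. We will use the following facts
from~\cite[\S2]{rub98} and~\cite{rub01}. The count is independent of the
choices, depends only on the isotopy class of $f$, and is additive under
composition. For given $f$ it is non-zero for only finitely many $\s$, and we
write $\SW(f)$ for the collection of these numbers. For $\gamma\in\diff(Z)$ we
have
\begin{equation}\label{natural}
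\SW(\gamma f\gamma^{-1},\gamma_*\s)=\pm\SW(f,\s).
\end{equation}
Modulo $2$, the count is defined for every diffeomorphism preserving $\s$, and
it is still additive and satisfies~\eqref{natural}.

Suppose instead that $k\ge1$, $d(\s)=-k-1$ and $b^+\geq k+3$. For a based map
$\alpha:S^k\to\diff(Z)$, the number $\SW(\alpha,\s)$ is the signed count of
solutions over a generic $(k+1)$-disc in $\Pi$ bounded by
\begin{equation}\label{orbit}
S^k\longrightarrow\Pi_0(\s),\qquad x\longmapsto\alpha(x)_*h .
\end{equation}
It does not depend on $h\in\Pi_0(\s)$, and it defines a homomorphism on
$\pi_k\diff(Z)$; see~\cite{ar}. Using pull-backs in~\eqref{orbit} would only
change the sign. If \eqref{orbit} is null-homotopic in $\Pi_0(\s)$, then
$\SW(\alpha,\s)=0$.

\subsection{Parameters adapted to a sphere}\label{adapted}

Let $a\in H_2(Z)$ be the non-zero class of a sphere as in Theorem~\ref{main}.
A \emph{tube} is a smooth embedding $e:S^2\times D^2\to Z$ whose core
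$e(S^2\times0)$ represents $a$. Two tubes are \emph{disjoint} if their images
are. Since $a^2=0$, every smoothly embedded sphere representing $a$ is the core
of arbitrarily thin tubes. Fix a $\spinc$ structure $\s$. We will associate to
each tube a contractible family of parameters in $\Pi_0(\s)$.

The Weitzenb\"ock formula gives universal constants $C_0,C_1>0$ such that every
solution of~\eqref{sw} satisfies
$$
\int_Z(R_g-C_1|\delta|)\,|\phi|^2+C_0\int_Z|\phi|^4\leq0,
$$
where $R_g$ is the scalar curvature. By the Cauchy-Schwarz inequality there is
a universal $C_2$ with
\begin{equation}\label{apriori}
\int_Z|q(\phi)|^2\leq C_2\int_Z(R_g-C_1|\delta|)_-^2,
\qquad t_-=\max(-t,0).
\end{equation}

Fix $\epsilon$ with $0<\epsilon<\min(1,2/C_1)$, and a class $u\in H^2(Z;\R)$
with $u(a)=4\pi\epsilon$. Let $\QQ$ be the convex space of pairs $(g,\theta)$,
where $g$ is a metric and $\theta$ is a closed $2$-form representing $u$. The
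group $\TT(Z)$ acts on $\QQ$, and the map
$$
\QQ\longrightarrow\Pi,\qquad(g,\theta)\longmapsto(g,\theta^{+})
$$
is equivariant. Define a continuous invariant function on $\QQ$ by
$$
E(g,\theta)=2C_2\int_Z(R_g-C_1|\theta|)_-^2\;-\;(2\pi c_1(\s)+u)^2 .
$$

Give $S^2$ the unit round metric, with area form $\nu$. Give $D^2$ a metric of
non-negative curvature which is a flat cylinder $dr^2+d\vartheta^2$ on a collar
of the boundary. Let $\zeta(r)\geq0$ be a non-zero bump function supported in
the interior of the collar. For $T\geq0$, let $g_T$ be the product metric on
$S^2\times D^2$ obtained by adding $T\zeta(r)\,dr^2$ to the metric on $D^2$.
This only lengthens the flat cylinder, so $R_{g_T}\geq2$. The area $\lambda(T)$
of the disc is a continuous, increasing, unbounded function of $T$.

For a tube $e$, put
$$
\QQ_e=\{(g,\theta)\in\QQ\mid e^*g=g_0,\ e^*\theta=\epsilon\nu\}.
$$
This is a convex set. Adding $T\,e_*(\zeta\,dr^2)$ to the metric of a point of
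$\QQ_e$ will be called \emph{stretching $e$ by $T$}. The integrand in the
definition of $E$ vanishes on the image of $e$, both before and after
stretching, because $2-C_1\epsilon>0$. Hence \emph{stretching does not change
$E$}.

As $c_1(\s)$ is characteristic and $a^2=0$, the integer $c_1(\s)(a)$ is even.
Since $0<\epsilon<1$, it follows that
$$
\kappa=\frac1{4\pi}\bigl(2\pi c_1(\s)(a)+4\pi\epsilon\bigr)^2>0 .
$$
Let $\VV_e\subset\QQ$ be the set of points obtained from some $y\in\QQ_e$ by
stretching $e$ by an amount $T$ with $\kappa\lambda(T)>E(y)$. The definition
shows that
\begin{equation}\label{equivariant}
f_*\VV_e=\VV_{f\circ e}\qquad\text{for }f\in\TT(Z).
\end{equation}

\begin{lemma}\label{empty}
The image of $\VV_e$ in $\Pi$ lies in $\Pi_0(\s)$.
\end{lemma}
\begin{proof}
Let $(g,\theta)\in\VV_e$, with $e^*g=g_T$, and suppose that $(A,\phi)$
solves~\eqref{sw} with $\delta=\theta^+$. The real $2$-form
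$\omega=iF_A+\theta$ is closed and represents $2\pi c_1(\s)+u$, and
$\omega^+=iq(\phi)$. By~\eqref{apriori} and $|\theta^+|\le|\theta|$,
$$
\int_Z|\omega|^2=2\int_Z|\omega^+|^2-[\omega]^2\leq E(g,\theta).
$$
On each sphere $e(S^2\times x)$ the period of $\omega$ is
$2\pi c_1(\s)(a)+4\pi\epsilon$. By Cauchy-Schwarz, the integral of $|\omega|^2$
over this sphere is at least $\kappa$. Integrating over the disc gives
$\int_Z|\omega|^2\geq\kappa\lambda(T)>E(g,\theta)$, a contradiction. The
argument includes the case $\phi=0$.
\end{proof}

\subsection{Several spheres at once}

The convexity of $\QQ_e$ allows parameters adapted to different tubes to be
patched together. No relation between the tubes is required, other than
disjointness.

\begin{lemma}\label{patch}
Let $B$ be a compact metric space, let $O_1,\dots,O_l$ be open subsets, and let
$B_i\subset O_i$ be compact. For each $i$ let $e_i(x)$, $x\in O_i$, be a
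family of tubes, continuous in the $C^\infty$ topology. Suppose that $e_i(x)$
and $e_j(x)$ are disjoint whenever $i\neq j$ and $x\in O_i\cap O_j$. Then there
is a continuous map $\Phi:B\to\QQ$ such that $\Phi(x)\in\VV_{e_i(x)}$ whenever
$x\in B_i$.
\end{lemma}
\begin{proof}
First note that finitely many sets $\QQ_e$, belonging to disjoint tubes, have a
common point. The prescribed metrics on the tubes extend over $Z$. If
$\theta_0$ is any closed form representing $u$, then $e^*\theta_0-\epsilon\nu$
has period zero on the core, and so is exact on $S^2\times D^2$. Extend
primitives on the tubes to a $1$-form $\xi$ on $Z$, and take
$\theta=\theta_0-d\xi$.

Choose continuous functions $\chi_i:B\to[0,1]$, equal to $1$ on $B_i$, with
compact supports $K_i\subset O_i$. Given $x_0\in B$, let
$I=\{i\mid x_0\in K_i\}$, and choose
$y\in\bigcap_{i\in I}\QQ_{e_i(x_0)}$. By the isotopy extension theorem with
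parameters~\cite{palais}, for $x$ near $x_0$ there are diffeomorphisms
$\psi_x$, isotopic to the identity and continuous in $x$, such that
$\psi_x\circ e_i(x_0)=e_i(x)$ for all $i\in I$. Shrink the neighborhood of
$x_0$ so that it misses $K_i$ for $i\notin I$. On this neighborhood,
$(\psi_x)_*y$ lies in $\QQ_{e_i(x)}$ whenever $x\in K_i$. These are convex
conditions, so a partition of unity gives a continuous map $\Phi_0:B\to\QQ$
which satisfies them everywhere.

Define $\Phi(x)$ from $\Phi_0(x)$ by stretching $e_i(x)$ by $T\chi_i(x)$, for
each $i$ with $x\in K_i$. The tubes concerned are disjoint, so stretching one
of them does not affect the others, and $E(\Phi(x))=E(\Phi_0(x))$. It suffices
to take $T$ so large that $\kappa\lambda(T)>\max_B E\circ\Phi_0$.
\end{proof}

\begin{lemma}\label{contractible}
For every tube $e$, the space $\VV_e$ is contractible.
\end{lemma}
\begin{proof}
It is homeomorphic to
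$\{(y,T)\in\QQ_e\times[0,\infty)\mid\kappa\lambda(T)>E(y)\}$. Choose a
continuous function $\tau:\QQ_e\to[0,\infty)$ with
$\kappa\lambda(\tau(y))>E(y)$. Since $\lambda$ is increasing, moving $T$
linearly to $\tau(y)$ is a deformation retraction onto the graph of $\tau$.
The graph is a copy of the non-empty convex set $\QQ_e$.
\end{proof}

For a single diffeomorphism, these lemmas give the following criterion.

\begin{lemma}\label{disjoint}
Suppose that $b^+(Z)\geq3$, and let $S,S'$ be disjoint smoothly embedded
spheres representing $a$. If $f\in\TT(Z)$ and $f(S)\cap S'=\emptyset$, then
$\SW(f)=0$.
\end{lemma}
\begin{proof}
Choose tubes $e,e'$ with cores $S,S'$, so thin that $e'$ is disjoint from both
$e$ and $f\circ e$. Fix $\s$ with $d(\s)=-1$. By Lemma~\ref{patch}, with $B$ a
point, $\VV_{e'}$ meets both $\VV_e$ and $\VV_{f\circ e}$. By
Lemma~\ref{contractible}, the union of these three sets is path connected. For
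$y\in\VV_e$, the union contains $y$ and $f_*y$, by~\eqref{equivariant}. Let $h$
be the image of $y$ in $\Pi$. Lemma~\ref{empty} gives a path from $h$ to $f_*h$
along which there are no solutions. Thus $\SW(f^{-1},\s)=0$, and so
$\SW(f,\s)=0$.
\end{proof}

\section{Limits of diffeomorphisms}

\subsection{Continuity of the invariants}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
The map $\SW$ is a homomorphism, and composition on the left with a fixed
diffeomorphism is continuous in each of the topologies concerned. So it is
enough to show that $\SW$ vanishes near the identity. Choose disjoint tubes
$e_0,e_1$, with images $N_0,N_1$. For $x,x'$ in the open disc, put
$$
S_x=e_0(S^2\times x),\qquad S'_{x'}=e_1(S^2\times x').
$$
Suppose that $\SW(f)\neq0$. By Lemma~\ref{disjoint},
\begin{equation}\label{meets}
f(S_x)\cap S'_{x'}\neq\emptyset\qquad\text{for all }x,x'.
\end{equation}
In particular, $f$ moves some point by at least $\dist(N_0,N_1)$. This proves
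the statement for the uniform topology.

For the Sobolev topologies it suffices to treat $p=2$. Let $\iota:Z\to\R^N$ be
the embedding; we use the induced metric on $Z$ and measure distances in
$\R^N$. Let $\pi:N_1\to D^2$ be the projection, and put
$U=N_0\cap f^{-1}(\operatorname{int}N_1)$. By~\eqref{meets}, for every $x$ the
map $\pi\circ f$ sends the open subset $U\cap S_x$ of $S_x$ onto the open disc.
The area formula gives a positive lower bound for $\int_{U\cap S_x}|df|^2$,
independent of $x$ and $f$. Integrating over $x$, we find $c>0$, independent of
$f$, with
$$
c\leq\int_U|df|^2\leq2\|df-d\iota\|_{L^2}^2+8\vol(U).
$$
Every point of $U$ is moved by at least $\dist(N_0,N_1)$, so
$$
\vol(U)\leq\dist(N_0,N_1)^{-2}\,\|f-\iota\|_{L^2}^2 .
$$
Hence $\|f-\iota\|_{W^{1,2}}$ has a positive lower bound which is independent
of $f$.
\end{proof}

For families there is an extra difficulty. A continuous family in $\dbar(Z)$
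can be approximated by diffeomorphisms one parameter at a time, but there is no
reason why nearby approximations should be joined by isotopies.
Lemma~\ref{patch} lets us do without such isotopies.

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Let $\alpha:S^k\to\diff(Z)$ be a based map which extends to
$\beta:D^{k+1}\to\dbar(Z)$. We may assume that $\beta(x)=\alpha(x/|x|)$ for
$|x|\geq1/2$. Each $\beta(x)$ acts trivially on homology. Uniformly close maps
are homotopic, so $\beta(x)$ is a uniform limit of elements of $\TT(Z)$.

Choose pairwise disjoint tubes $e_0,\dots,e_{k+1},e_*$, with images
$N_0,\dots,N_{k+1},N_*$. By compactness there is $\eta>0$ such that, for every
$x$, the images of these $k+3$ sets under the homeomorphism $\beta(x)$ are at
distance more than $2\eta$ from one another.

Take the barycentric subdivision of a triangulation of $D^{k+1}$. For a vertex
$v$, let $O_v$ be its open star, and let $i(v)\in\{0,\dots,k+1\}$ be the
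dimension of the original simplex with barycenter $v$. If $v\neq w$ and $O_v$
meets $O_w$, then $i(v)\neq i(w)$. Make the triangulation so fine that
$\beta(x)$ is uniformly within $\eta/2$ of $\beta(v)$ for $x\in O_v$. Choose
$f_v\in\TT(Z)$ uniformly within $\eta/2$ of $\beta(v)$.

To $O_v$ assign the constant family of tubes $f_v\circ e_{i(v)}$. For
$x\in O_v$, the image of this tube lies within $\eta$ of $\beta(x)(N_{i(v)})$.
To the collar $O_*=\{|x|>1/2\}$ assign the family $\beta(x)\circ e_*$, which is
continuous in the $C^\infty$ topology. By the choice of $\eta$, these families
satisfy the disjointness hypothesis of Lemma~\ref{patch}. Choose compact sets
$B_v\subset O_v$ which cover the disc, and put $B_*=S^k$.

Fix $\s$ with $d(\s)=-k-1$, and let $\Phi:D^{k+1}\to\QQ$ be given by
Lemma~\ref{patch}. Let $\VV$ be the union of the sets $\VV_e$ over all tubes.
Since the $B_v$ cover the disc, $\Phi$ takes values in $\VV$. For $x\in S^k$ we
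have $\alpha(x)^*\Phi(x)\in\VV_{e_*}$, by~\eqref{equivariant}. By
Lemma~\ref{contractible}, this map $S^k\to\VV_{e_*}$ is homotopic to a constant
$y$. Applying $\alpha(x)_*$ to the homotopy shows that $\Phi|_{S^k}$ is
homotopic in $\VV$ to $x\mapsto\alpha(x)_*y$. The latter map is therefore
null-homotopic in $\VV$. Let $h$ be the image of $y$ in $\Pi$. By
Lemma~\ref{empty}, the map~\eqref{orbit} is null-homotopic in $\Pi_0(\s)$, and
so $\SW(\alpha,\s)=0$.
\end{proof}

Let $\overline{\TT}(Z)$ be the closure of $\TT(Z)$ in $\homeo(Z)$. It is the
open subgroup of $\dbar(Z)$ acting trivially on homology. By the theorem of
Perron and Quinn, $\pi_0\overline{\TT}(Z)$ is the kernel of
$\pi_0\dbar(Z)\to\pi_0\homeo(Z)$.

\begin{lemma}\label{extend}
Under the hypotheses of Theorem~\ref{main}(1), $\SW$ extends to a locally
constant homomorphism on $\overline{\TT}(Z)$ with the same image.
\end{lemma}
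\begin{proof}
Let $W$ be an open neighborhood of the identity in $\homeo(Z)$ such that $\SW$
vanishes on $\TT(Z)\cap W^{-1}W$. For $F\in\overline{\TT}(Z)$, the set
$\TT(Z)\cap FW$ is non-empty and $\SW$ is constant on it. Define $\SW(F)$ to be
this constant. The extension is constant on $\overline{\TT}(Z)\cap FW$, and it
is a homomorphism because $\TT(Z)$ is dense.
\end{proof}

In particular, if $\SW(f)\neq0$, then any compact subset of $\homeo(Z)$
contains only finitely many iterates of $f$. So no diffeomorphism smoothly
isotopic to $f$ is topologically conjugate to an isometry.

\subsection{Examples}\label{exsec}

We begin with an elementary fact about lattices.

\begin{lemma}\label{orbits}
In an odd indefinite unimodular lattice of rank at least $3$, every non-zero
vector has an infinite orbit under the automorphism group.
\end{lemma}
\begin{proof}
Let $v\neq0$. The lattice is diagonal, so its isotropic vectors span it over
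the rationals. Choose an isotropic $w$ with $v\cdot w\neq0$, and a vector $z$
orthogonal to $w$ and not proportional to it. For $t\in\Z$, the transvection
$$
x\longmapsto x+2t(x\cdot w)z-2t(x\cdot z)w-2t^2(z\cdot z)(x\cdot w)w
$$
is an automorphism. The images of $v$ are distinct modulo $w$.
\end{proof}

The next lemma is a version of the constructions in~\cite{rub98,rub99,bk}; we
include the short proof. It uses two results.
\begin{itemize}
\item Wall's theorem~\cite{wall}: if $X$ is closed, simply connected and
indefinite, then every automorphism of the intersection form of
$X\#(S^2\times S^2)$ is induced by a diffeomorphism.
\item A case of the gluing formula of Baraglia and Konno~\cite{bk}. Let $X$ be
closed and simply connected with $b^+(X)>1$, and let $d(\s_X)=0$. Let $\s_0$ be
the spin structure on $S^2\times S^2$. Let $r$ be the connected sum of $\id_X$
with a diffeomorphism of $S^2\times S^2$ which fixes a ball and acts by $-1$ on
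$H^2$. Then
\begin{equation}\label{gluing}
\SW(r,\s_X\#\s_0)\equiv\SW(X,\s_X)\pmod2 .
\end{equation}
\end{itemize}

\begin{lemma}\label{rank}
Let $Z=Z_{m,n}$ with $m\geq4$ even and $n>5m$. Then $Z$ has an
$S^2\times S^2$ summand, every automorphism of its intersection form is induced
by a diffeomorphism, and $\SW(\TT(Z))\cong\Z^\infty$.
\end{lemma}
\begin{proof}
Write $m=2l$ and $n=10l+j$, so that $l\geq2$ and $j\geq1$. Let
$X=E(l)\#j\cpbar$, where $E(l)$ is the simply connected elliptic surface
without multiple fibers and with Euler characteristic $12l$. We have
$E(l)\#\cp^2\cong Z_{2l,10l-1}$ and
$\cpbar\#(S^2\times S^2)\cong\cp^2\#2\cpbar$; see~\cite{gs}. Hence
$Z\cong X\#(S^2\times S^2)$, and Wall's theorem applies.

The canonical $\spinc$ structure $\s_X$ of the K\"ahler surface $X$ has
$d(\s_X)=0$, $\SW(X,\s_X)=\pm1$ and $c_1(\s_X)\neq0$. There are finitely many
basic classes, so by Lemma~\ref{orbits} some automorphism $\Lambda$ of $H^2(X)$
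takes $c_1(\s_X)$ to a class which is not basic. Let $\gamma\in\diff(Z)$
satisfy $\gamma_*=\Lambda\oplus1$. Then $f=r^{-1}\gamma^{-1}r\gamma$ lies in
$\TT(Z)$. For $\s=\s_X\#\s_0$, equations~\eqref{natural} and~\eqref{gluing}
give
$$
\SW(f,\s)\equiv\SW(r,\s)+\SW(r,\gamma_*\s)\equiv1+0\pmod2 .
$$
By Lemma~\ref{orbits} and Wall's theorem, the orbit of $\s$ under $\diff(Z)$ is
infinite. By~\eqref{natural}, every element of this orbit is in the support of
the invariant of some conjugate of $f$. Each support is finite, so
$\SW(\TT(Z))$ is not finitely generated. It is a subgroup of a countable free
abelian group, and therefore it is isomorphic to $\Z^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{examples}]
Part (1) follows from Lemmas~\ref{extend} and~\ref{rank}. The case $p\geq2$ of
part (2) follows from Theorem~\ref{main} and Lemma~\ref{rank}.

Let $p<2$, and choose $\mu>0$ with $p(1+\mu)<2-2\mu$. The manifold $Z$ has a
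Morse function $H$ with one maximum, all other critical points having index $0$
or $2$. Around these other critical points, choose disjoint charts in which
$H=\text{const}-|x|^2+|y|^2$, where $\dim x\in\{0,2\}$. Choose a vector field
$v$ which equals $(\mu x,-y)$ in these charts and satisfies $dH(v)<0$ away from
the critical points of $H$. Let $\psi_t$ be its flow. Since all metrics on $Z$
are comparable, we may make our estimates in one which is Euclidean in the
charts.

After an isotopy, a given $f\in\TT(Z)$ is the identity near the maximum. It is
then supported in a set $C=\{H\leq b\}$ with $b<\max H$. A forward orbit
starting in $C$ stays in $C$. Outside the charts, $dH(v)$ is bounded away from
zero on $C$, so the total time the orbit spends outside the charts is uniformly
bounded. Inside the charts, the divergence of $v$ is at most $-2+2\mu$, and the
logarithmic derivative of the length of a tangent vector along the flow lies in
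$[-1,\mu]$. So there is a constant $K$ such that, for $t\geq0$ and at all
points of $C$,
$$
\|d\psi_t\|\leq Ke^{\mu t},\qquad\|(d\psi_t)^{-1}\|\leq Ke^{t},
\qquad\vol\psi_t(C)\leq Ke^{(-2+2\mu)t}.
$$
The diffeomorphism $f_t=\psi_tf\psi_t^{-1}$ is isotopic to $f$ and is the
identity outside $\psi_t(C)$. On $\psi_t(C)$ its derivative is bounded by a
constant times $e^{(1+\mu)t}$. Therefore
$$
\|f_t-\iota\|^p_{W^{1,p}}\leq K'e^{(p(1+\mu)-2+2\mu)t},
$$
which tends to zero as $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{higher}]
For each $k\geq1$, Auckly and Ruberman~\cite{ar} construct a closed simply
connected $Z$, with an $S^2\times S^2$ summand and $b^+\geq k+3$, and a subgroup
$$
G\subset\ker\bigl(\pi_k\diff(Z)\to\pi_k\homeo(Z)\bigr)
$$
whose integer Seiberg-Witten invariants $\SW(G)$ have infinite rank. By
Theorem~\ref{main}(2), the surjection $G\to\SW(G)\cong\Z^\infty$ factors through
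the image of $G$ in $\pi_k\dbar(Z)$. This image is abelian, so it contains a
copy of $\Z^\infty$, and it dies in $\pi_k\homeo(Z)$.
\end{proof}

\subsection{Reflections in spheres of self-intersection $+1$}

A neighborhood of a sphere $S$ with $S\cdot S=1$ is a punctured $\cp^2$. A
reflection $\rho^S$ is obtained from complex conjugation by isotoping it to be
the identity near the puncture, and then extending by the identity. It acts on
homology by $x\mapsto x-2(x\cdot S)S$. Any choice of $\rho^S$ will do below.

\begin{proof}[Proof of Theorem~\ref{reflections}]
Write $\rho=\rho^{S_1}$, and identify a $\spinc$ structure with the
characteristic class in $H_2(Z)$ dual to its first Chern class. We first find
$\varphi\in\TT(Z)$ such that the support of $\SW(\varphi)$ is not preserved by
$\rho_*$.

By Lemma~\ref{rank}, there is $f\in\TT(Z)$ for which the support $F$ of
$\SW(f)$ is non-empty. Let $c\in F$. By Lemmas~\ref{orbits} and~\ref{rank}, the
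class $s=\gamma_*^{-1}[S_1]$ takes infinitely many values as $\gamma$ ranges
over $\diff(Z)$. The diffeomorphism $\gamma^{-1}\rho\gamma$ sends $c$ to
$c-2(c\cdot s)s$. The integer $c\cdot s$ is odd, because $c$ is characteristic
and $s^2=1$. Hence this image determines $s$ up to sign, and $c$ has infinitely
many such images. Since $F$ is finite, some $\gamma^{-1}\rho\gamma$ does not
preserve $F$. By~\eqref{natural}, $\varphi=\gamma f\gamma^{-1}$ has the required
property.

It follows that $\SW(\rho^{-1}\varphi\rho)$ and $\SW(\varphi)$ have different
supports, so their difference $\Delta$ is non-zero. Put
$g_j=(\rho^{S_0})^{-1}\rho_j$. Since $S_0$ and $S_1$ are homologous, $g_j$ lies
in $\TT(Z)$, and so $\rho_j$ is topologically isotopic to $\rho^{S_0}$.
Moreover
$$
g_j=g_0\,(\rho^{-1}\varphi\rho)^j\,\varphi^{-j},
\qquad\text{so}\qquad
\SW(g_j)=\SW(g_0)+j\Delta .
$$
These elements of a free abelian group are distinct, and at most one of them is
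zero. Both assertions now follow from Lemma~\ref{extend}.
\end{proof}

For example, with $l\geq2$ and $j\geq1$, take
$$
X_0=E(l)\#(j+1)\cpbar,\qquad X_1=Z_{2l-1,\,10l+j}.
$$
These manifolds are homeomorphic, and their Seiberg-Witten invariants show that
they are not diffeomorphic. Both become $Z_{2l,10l+j}$ after connected sum with
$\cp^2$. Their intersection forms are isomorphic, so by Wall's theorem the two
complex lines can be made homologous. Theorem~\ref{reflections} then gives
homotopic, non-isotopic reflections in spheres whose blow-downs are $X_0$
and~$X_1$.

\subsection{The Yang-Mills version}

The invariant used for the examples in~\cite{rub98} is the count $D_Z(f)$ of
anti-self-dual connections along a path of metrics from $g$ to $f^*g$. It is
associated to an $\SO(3)$ bundle $P$ with $w_2(P)\ne0$ whose moduli space has
formal dimension $-1$, and it is defined when $b^+\geq3$.

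\begin{theorem}\label{ym}
Suppose that $Z$ contains a smoothly embedded sphere of self-intersection $0$
on which $w_2(P)$ is non-zero. Then $D_Z$ is locally constant on $\TT(Z)$ in
the uniform topology, and in the $W^{1,p}$ topology for $p\geq2$.
\end{theorem}
\begin{proof}
Let $a$ be the class of the sphere. There is $\kappa>0$ such that every
connection on the non-trivial $\SO(3)$ bundle over the round $2$-sphere has
$\int|F|^2\geq\kappa$. Indeed, if $\int|F|$ is small, then the holonomies
around a family of based loops sweeping out the sphere stay near the identity,
and the bundle is trivial.

Now repeat section~\ref{adapted}, with $\QQ$ the space of metrics, with this
value of $\kappa$, and with $E$ the constant function equal to the energy
$\int_Z|F|^2$ of an anti-self-dual connection on $P$, as given by the
Chern-Weil formula. For a metric in $\VV_e$, every connection on $P$ has energy
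at least $\kappa\lambda(T)>E$. Thus the moduli space is empty, which is the
analogue of Lemma~\ref{empty}. The proofs of
Lemmas~\ref{patch}--\ref{disjoint} and of Theorem~\ref{main}(1) then apply
without change.
\end{proof}

This covers the diffeomorphisms of $Z=X_0\#\cp^2\#2\cpbar$ constructed
in~\cite{rub98}, provided that $w_2(P)\neq w_2(Z)$. To see this, choose an
orthogonal basis $x_i,y_j$ of $H_2(Z)$, with $x_i^2=1$ and $y_j^2=-1$, in which
$x_1$ is the line in $\cp^2$ and $y_1$ is the first exceptional sphere. The
class $x_1+y_1$ is represented by a sphere. By Wall's theorem, so is every
$x_i+y_j$. If $w_2(P)$ vanished on all of these classes, it would take the same
value on every basis vector, and so would equal $0$ or $w_2(Z)$.

\subsection{Discussion}\label{discussion}

The sphere in Theorem~\ref{main} is used in an essential way. We do not know
whether the integer invariants are continuous in the uniform topology on every
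simply connected $4$-manifold. The corresponding assertion for the torsion
invariants coming from stable homotopy is false: the invariant used
in~\cite{kpt} is non-zero on diffeomorphisms of $S^4$ arbitrarily close to the
identity. Our methods also say nothing about whether $\cp^2$ or
$S^2\times S^2$ has exotic diffeomorphisms, a question raised in~\cite{kpt}.

Theorem~\ref{reflections} changes the identification of $X_1\#\cp^2$ with $Z$,
and its proof does not use any difference between $X_0$ and $X_1$. It leaves
open the strongest reading of Ruberman's conjecture, which is that the isotopy
class of $\rho^S$ determines the gauge-theoretic invariants of the manifold
obtained by blowing down $S$.

\begin{thebibliography}{99}

\bibitem{ar} D.~Auckly and D.~Ruberman, \emph{Families of diffeomorphisms,
embeddings, and positive scalar curvature metrics via Seiberg-Witten theory},
arXiv:2501.11892.

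\bibitem{baraglia} D.~Baraglia, \emph{An adjunction inequality obstruction to
isotopy of embedded surfaces}, Math. Res. Lett. \textbf{31} (2024).

\bibitem{bk} D.~Baraglia and H.~Konno, \emph{A gluing formula for families
Seiberg-Witten invariants}, Geom. Topol. \textbf{24} (2020), 1381--1456.

\bibitem{ds} S.~K. Donaldson and D.~P. Sullivan, \emph{Quasiconformal
$4$-manifolds}, Acta Math. \textbf{163} (1989), 181--252.

\bibitem{gghkp} D.~Gabai, D.~T. Gay, D.~Hartman, V.~Krushkal and M.~Powell,
\emph{Pseudo-isotopies of simply connected $4$-manifolds}, Forum Math. Pi
\textbf{14} (2026), e9.

\bibitem{gs} R.~E. Gompf and A.~I. Stipsicz, \emph{$4$-manifolds and Kirby
calculus}, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.

\bibitem{jannaud} A.~Jannaud, \emph{Dehn-Seidel twist, $C^0$ symplectic
topology and barcodes}, arXiv:2101.07878.

\bibitem{kpt} S.~Kang, J.~Park and M.~Taniguchi, \emph{Exotic diffeomorphisms
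and psc metrics on the $4$-sphere}, arXiv:2611.37808.

\bibitem{konno:adjunction} H.~Konno, \emph{A cohomological Seiberg-Witten
invariant emerging from the adjunction inequality}, J. Topol. \textbf{15}
(2022), 108--167.

\bibitem{konno:survey} H.~Konno, \emph{Diffeomorphism groups and gauge theory
for families}, arXiv:2604.15087.

\bibitem{km} P.~B. Kronheimer and T.~S. Mrowka, \emph{The genus of embedded
surfaces in the projective plane}, Math. Res. Lett. \textbf{1} (1994),
797--808.

\bibitem{muller} S.~M\"uller, \emph{Uniform approximation of homeomorphisms by
diffeomorphisms}, Topology Appl. \textbf{178} (2014), 315--319.

\bibitem{munkres} J.~Munkres, \emph{Obstructions to the smoothing of
piecewise-differentiable homeomorphisms}, Ann. of Math. \textbf{72} (1960),
521--554.

\bibitem{palais} R.~S. Palais, \emph{Local triviality of the restriction map
for embeddings}, Comment. Math. Helv. \textbf{34} (1960), 305--312.

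\bibitem{perron} B.~Perron, \emph{Pseudo-isotopies et isotopies en dimension
quatre dans la cat\'egorie topologique}, Topology \textbf{25} (1986), 381--397.

\bibitem{quinn} F.~Quinn, \emph{Isotopy of $4$-manifolds}, J. Differential
Geom. \textbf{24} (1986), 343--372.

\bibitem{rub98} D.~Ruberman, \emph{An obstruction to smooth isotopy in
dimension $4$}, Math. Res. Lett. \textbf{5} (1998), 743--758.

\bibitem{rub99} D.~Ruberman, \emph{A polynomial invariant of diffeomorphisms of
$4$-manifolds}, Geom. Topol. Monogr. \textbf{2} (1999), 473--488.

\bibitem{rub01} D.~Ruberman, \emph{Positive scalar curvature, diffeomorphisms
and the Seiberg-Witten invariants}, Geom. Topol. \textbf{5} (2001), 895--924.

\bibitem{wall} C.~T.~C. Wall, \emph{Diffeomorphisms of $4$-manifolds}, J.
London Math. Soc. \textbf{39} (1964), 131--140.

\bibitem{white} B.~White, \emph{Homotopy classes in Sobolev spaces and the
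existence of energy minimizing maps}, Acta Math. \textbf{160} (1988), 1--17.

\end{thebibliography}

\end{document}
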